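\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Coarse}{\mathit{Coarse}}
\newcommand{\Exact}{\mathit{Exact}}
\newcommand{\co}{\mathrm{co}}
\newcommand{\ex}{\mathrm{ex}}

\begin{document}
\title{\Large Monotone Query Complexity Revisited:\\ A Nearly Quadratic Advantage for Las Vegas Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{query complexity} of a Boolean function is the number of input bits that must be read to evaluate it. Zero-error randomization can reduce this number at most quadratically. For general total functions a nearly quadratic saving has been known since 2015. For \emph{monotone} functions, the largest saving we know of in the literature is still that of the NAND tree from the 1980s, whose $N$ queries drop to $\Theta(N^{0.7537\ldots})$.

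We determine the optimal exponent for monotone functions. For every large $N$ we construct a total monotone function on $N$ bits that needs $N^{1-o(1)}$ deterministic queries, and we show that:
\begin{itemize}
\item It has a zero-error algorithm making $N^{1/2+o(1)}$ expected queries. Thus the Saks--Wigderson conjecture fails even for monotone functions.
\item Its degree as a real polynomial is $N^{1/2+o(1)}$, which also gives the optimal exponent.
\item Consequently, the exponent $2$ in the Lov\'asz--Saks log-rank theorem for monotone functions cannot be lowered.
\end{itemize}
The function is a tree of identical gates. Its encoding and the analysis of its randomized recursion adapt two ideas from work on Subtree Isomorphism. The main new tool is an elimination procedure that makes a gate monotone while keeping the number of expensive recursive calls small.
\end{abstract}

\section{Introduction}

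Decision trees are one of the few models in which the power of randomness can be measured unconditionally. For $f:\{0,1\}^N\to\{0,1\}$, let $D(f)$ be the number of bits that an optimal deterministic algorithm reads in the worst case. Let $R_0(f)$ be the worst-case expected number read by an optimal Las Vegas algorithm, i.e., a randomized algorithm that never errs, and let $R(f)$ be the bounded-error analogue. Let $\deg(f)$ be the degree of the multilinear real polynomial that represents $f$.

This paper is about \emph{monotone} functions, for which changing an input bit from $0$ to $1$ never decreases the output. They include game trees, connectivity, matchings and subgraph containment, and they supplied the first examples of the subject. We ask how much smaller than $D(f)$ the quantity $R_0(f)$ can be when $f$ is monotone.

\paragraph{Previous results.}
Every total function satisfies $D(f)\le R_0(f)^2$ \cite{BI,HH,Tardos}. For monotone functions one also has $D(f)=O(R(f)^2)$ and $D(f)\le\deg(f)^2$ \cite{Nisan,BdW}; the appendix recalls the short argument.

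In the other direction, Snir \cite{Snir} observed that a complete binary NAND tree can be evaluated without reading most of its leaves. At even depth this is a monotone function, namely an alternating AND-OR tree. Saks and Wigderson \cite{SW} showed that it has $R_0=\Theta(D^{0.7537\ldots})$, and conjectured that no total function has a larger gap.

The conjecture was refuted in 2015 by Ambainis, Balodis, Belovs, Lee, Santha and Smotrovs \cite{ABBLSS}, and independently by Mukhopadhyay and Sanyal \cite{MS}. The former obtained the nearly optimal $R_0=\widetilde O(\sqrt D)$. Both works build on the pointer function of G\"o\"os, Pitassi and Watson \cite{GPW}, which gave a nearly quadratic gap between $D$ and $\deg$. These functions are not monotone, since raising a single bit can destroy a pointer. As far as we know, no published monotone function beats the NAND tree, and none comes close to a quadratic gap between $D$ and $\deg$.

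There were reasons to expect the monotone case to be different. Read-once formulas satisfy $R_0=\Omega(D^{0.51})$ \cite{HW}, and Amano \cite{Amano} raised this exponent to $0.746$. Nonconstant monotone functions with a transitive symmetry group satisfy $R_0=\Omega(N^{2/3})$ \cite{OSSS}. So a quadratic gap is impossible in both of these classes.

\paragraph{Main results.}
We show that monotonicity alone does not limit the exponent. Logarithms are to base $2$.

\begin{theorem}\label{thm:main}
For every sufficiently large $N$ there is a total monotone function $f:\{0,1\}^N\to\{0,1\}$ with
\[
D(f)\ge N\cdot 2^{-O(\sqrt{\log N\log\log N})}
\qquad\text{and}\qquad
R_0(f)\le \sqrt N\cdot 2^{O(\sqrt{\log N\log\log N})}.
\]
In particular, $D(f)\ge R_0(f)^{2-o(1)}$.
\end{theorem}

The NAND tree has $D=\Theta(R_0^{1.3267\ldots})$. Theorem~\ref{thm:main} raises this exponent to $2$, which is best possible for monotone functions with zero, one-sided or two-sided error. The same function settles the corresponding question for polynomials.

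\begin{theorem}\label{thm:deg}
The function in Theorem~\ref{thm:main} also satisfies $\deg(f)\le \sqrt N\cdot 2^{O(\sqrt{\log N\log\log N})}$. In particular, $D(f)\ge\deg(f)^{2-o(1)}$.
\end{theorem}

We do not know whether the $N^{o(1)}$ factors can be made polylogarithmic, as they can for general functions.

\paragraph{Techniques and other results.}
We start from two ideas in the work of Abboud, Backurs, Hansen, Vassilevska Williams and Zamir on Subtree Isomorphism \cite{ABHVZ}.

The first is their index gadget. They write an index followed by its bitwise complement, so that containment, which is a monotone relation, can test equality. We use this encoding, also known as dual-rail logic, on every wire of a tree of gates. A wire carries two bits. The \emph{proper} values $01$ and $10$ are incomparable, so a monotone gate is free to compute a non-monotone function of them. The difficulty is that a total function must also deal with the \emph{improper} values $00$ and $11$.

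The second idea is their randomized recursion, which follows \cite{Snir,SW}. A local protocol at each node skips recursive calls, the costs of two kinds of calls are tracked separately, and the running time grows like the top eigenvalue of a $2\times2$ matrix. Their two kinds are calls answering ``yes'' and calls answering ``no''. Ours are \emph{coarse} calls, which need not tell $00$ from $11$, and \emph{exact} calls, which must. We design a gate of deterministic complexity $\Omega(w^2)$ whose matrix, up to logarithmic factors, is
\[
\begin{pmatrix} w&0\\ w^2&w\end{pmatrix}.
\]
The large entry does not affect the eigenvalues. An exact call can therefore afford a coarse call to \emph{every} child, as long as it makes few exact calls. Our main technical step, Lemma~\ref{lem:gate}, is a monotone way of handling improper inputs that has this property.

The construction has a consequence in communication complexity. For a Boolean function $F$, let $M_F$ be the matrix with entries $F(x\wedge y)$, where $\wedge$ is the bitwise AND. Lov\'asz and Saks \cite{LS} (see also \cite{BdW01}) proved the log-rank conjecture for monotone $F$: the deterministic communication complexity of $M_F$ is $O(\log^2\operatorname{rank}M_F)$. Their exponent is optimal.

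\begin{theorem}\label{thm:cc}
There is a family of monotone functions $F$, with $\operatorname{rank}M_F\to\infty$, for which the deterministic communication complexity of $M_F$ is at least $(\log\operatorname{rank}M_F)^{2-o(1)}$.
\end{theorem}

\paragraph{Other related work.}
On proper inputs, our gate looks for a player who beats all others. Pairwise conflicting certificates of this kind underlie \cite{GPW,ABBLSS}, and Ben-David and Kothari \cite{BK} recently used a tournament with a unique champion to separate $R$ from certificate complexity. Halving a set of candidates with a random pivot is standard; see, e.g., \cite{MPS}. Al-Dhalaan and Ben-David \cite{AB} showed that the growth rate of $R_0$ under repeated composition is the larger of the rates of $R$ and of certificate complexity. There, too, an expensive check becomes negligible in a deep recursion. Our four wire values are those of Belnap's logic \cite{Belnap}.

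The pointer separations have been made transitive, without monotonicity, by Chakraborty, Kayal and Paraashar \cite{CKP}. Our function is not transitive, and it does not bear on the randomized Aanderaa--Karp--Rosenberg conjecture for monotone graph properties, where Sun \cite{Sun} recently gave an $\Omega(n^{3/2})$ lower bound for $n$ vertices.

\section{Deterministic Lower Bounds}\label{sec:LB}

In this section we construct the function and prove that it is monotone and hard for deterministic algorithms. Let $w\ge8$ be a power of two, and set
\[
s=8w^2,\qquad c=2\log s+1=4\log w+7,\qquad n=cw^2,\qquad q=w^2/64 .
\]

\subsection{Hardness for a Tournament Gadget}

We begin with a partial, non-monotone function of $n$ bits. Its inputs are indexed by \emph{cells} $(\ell,u,v)\in[c]\times[w]\times[w]$, which form $c$ square matrices. A cell is \emph{diagonal} if $u=v$. The \emph{column} $(\ell,v)$ consists of the cells $(\ell,u,v)$ with $u\in[w]$. The \emph{cross} $(\ell,v)$ consists of the cells $(\ell,u,v)$ and $(\ell,v,u)$ with $u\in[w]$. There are $cw$ crosses.

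There are $s$ \emph{players}. Half of them have \emph{label} $0$ and half have label $1$. Every player $a$ has a word $(a[1],\ldots,a[c])\in[w]^c$, to be chosen below. The \emph{support} $S_a$ is the union of the crosses $(\ell,a[\ell])$ over $\ell\in[c]$, so $|S_a|\le2cw$.

Given $z\in\{0,1\}^n$, we say that $a$ \emph{attacks} $b$ if $z_{\ell,a[\ell],b[\ell]}=1$ for some $\ell$. Player $a$ \emph{beats} $b$ if $a$ attacks $b$ and $b$ does not attack $a$. A \emph{champion} is a player who beats every other player. Two facts are immediate:
\begin{itemize}
\item No player beats itself, and no two players beat each other. Hence there is at most one champion.
\item The cells of $S_a$ determine which players $a$ beats and which players beat $a$.
\end{itemize}
Let $g(z)$ be the label of the champion. It is undefined if there is no champion.

\paragraph{Choosing the words.}
Call a set $Z$ of cells \emph{sparse} if it has at most $w/4$ cells in each column. We say that $Z$ \emph{blocks} $a$ if there is a player $b\ne a$ with $(\ell,a[\ell],b[\ell])\in Z$ for all $\ell\in[c]$.

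\begin{lemma}\label{lem:words}
The words can be chosen so that
\begin{enumerate}
\item for every $(\ell,v)$, at most $16w$ players $a$ have $a[\ell]=v$;
\item every sparse set blocks fewer than $2w^2$ players.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose all letters independently and uniformly. Each count in the first property has mean $8w$. By the Chernoff bound, that property fails with probability at most $cw\,e^{-8w/3}<1/2$.

For the second property, put $t=w^2$ and suppose that a sparse $Z$ blocks at least $2t$ players. For $j=1,\ldots,t$, pick a blocked player $a_j$ outside $\{a_1,b_1,\ldots,a_{j-1},b_{j-1}\}$, and let $b_j\neq a_j$ witness that it is blocked. This is possible because fewer than $2t$ players are excluded.

Now fix a sparse $Z$ and a sequence $a_1,b_1,\ldots,a_t,b_t$ satisfying these distinctness conditions. Let $E_j$ be the event that $(\ell,a_j[\ell],b_j[\ell])\in Z$ for all $\ell$. Condition on all words except that of $a_j$. This determines $E_1,\ldots,E_{j-1}$, and by sparsity $E_j$ has conditional probability at most $4^{-c}$. So all $t$ events hold with probability at most $4^{-ct}$. There are at most $2^{ct}$ sets $Z$ and $s^{2t}$ sequences. The second property therefore fails with probability at most
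\[
2^{ct}s^{2t}4^{-ct}=(s^22^{-c})^t=2^{-t}<1/2 .\qedhere
\]
\end{proof}

Fix such words from now on. Call a partial Boolean function \emph{$d$-hard} if an adversary can answer queries so that, after any sequence of fewer than $d$ distinct queries, the answers extend both to an input of value $0$ and to an input of value $1$. Such a function needs at least $d$ deterministic queries.

\begin{lemma}\label{lem:adv}
The function $g$ is $q$-hard.
\end{lemma}

\begin{proof}
The adversary maintains a sparse set $Z$, which initially consists of the diagonal cells. It answers $0$ on diagonal cells. On any other cell, it answers $0$ and adds the cell to $Z$ if the cell's column has fewer than $w/4$ cells of $Z$. Otherwise it answers $1$.

Consider the situation after fewer than $q$ queries. Call a column \emph{spoiled} if it contains an answer $1$. A spoiled column has received at least $w/4$ queries, so at most $w/16$ columns are spoiled. Call a player $a$ \emph{good} if it is not blocked by $Z$ and none of the columns $(\ell,a[\ell])$ is spoiled. By Lemma~\ref{lem:words}, fewer than $2w^2+16w\cdot w/16=3w^2$ players are not good. Each label is carried by $4w^2$ players, so there is a good player of either label.

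It remains to make a given good player $a$ the champion. Set every unqueried cell $(\ell,a[\ell],v)$ with $v\ne a[\ell]$ to $1$, and set all other unqueried cells to $0$. Each column $(\ell,a[\ell])$ is then all zero, so nobody attacks $a$. For any $b\ne a$, some cell $(\ell,a[\ell],b[\ell])$ lies outside $Z$. This cell is not diagonal and was not answered $0$, so its value is $1$. Hence $a$ beats $b$.
\end{proof}

\subsection{A Monotone Gate}

Order $L=\{0,1\}^2$ coordinatewise, and write $\bot=00$ and $\top=11$. A bit $\sigma$ is encoded by the proper value $\widehat\sigma=(\sigma,1-\sigma)$. Note that $\widehat\sigma\le\widehat\tau$ only if $\sigma=\tau$. We will extend $g$ to a monotone map $G:L^n\to L$.

A \emph{certificate} $\alpha$ consists of a player $a$ together with an assignment of bits to $S_a$ that makes $a$ the champion. It inherits the label of $a$ and the support $S_\alpha=S_a$. For $i\in S_\alpha$, let $\alpha_i\in\{\widehat0,\widehat1\}$ be the encoding of the bit assigned to cell $i$. An input $x\in L^n$ \emph{matches} $\alpha$ if $x_i=\alpha_i$ for all $i\in S_\alpha$.

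Any two distinct certificates disagree on a cell common to their supports. This is clear if they belong to the same player. If they belong to different players and agreed on all common cells, a common extension would have two champions.

\paragraph{The elimination procedure.}
The obvious monotone extension outputs $\top$ when $x$ matches no certificate but lies above one. To evaluate it, we would have to search through the improper inputs for such a certificate, and we have no good bound on how many of them the search would examine. Instead, we let the certificates that might lie below $x$ compete with those that might lie above $x$. A cell is examined only while both sides use it.

Number the cells $1,\ldots,n$ in any fixed order. Given $x\in L^n$, let $\A_0$ and $\B_0$ both be the set of all certificates. For $i=1,\ldots,n$, call cell $i$ \emph{active} if it lies in the support of some member of $\A_{i-1}$ and also in the support of some member of $\B_{i-1}$. If $i$ is not active, put $\A_i=\A_{i-1}$ and $\B_i=\B_{i-1}$. If it is active, put
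\begin{align*}
\A_i&=\A_{i-1}\setminus\{\alpha: i\in S_\alpha\text{ and }\alpha_i\not\le x_i\},\\
\B_i&=\B_{i-1}\setminus\{\beta: i\in S_\beta\text{ and }x_i\not\le\beta_i\}.
\end{align*}
The procedure looks at $x_i$ only when $i$ is active.

\begin{claim}\label{cl:end}
If $\alpha\in\A_n$ and $\beta\in\B_n$, then $\alpha=\beta$ and $x$ matches $\alpha$. Conversely, if $x$ matches $\alpha$, then $\alpha\in\A_n\cap\B_n$.
\end{claim}

\begin{proof}
Every $i\in S_\alpha\cap S_\beta$ was active, and neither certificate was deleted at step $i$. Hence $\alpha_i\le x_i\le\beta_i$. Since $\alpha_i$ and $\beta_i$ are proper, all three values are equal. So $\alpha$ and $\beta$ agree on their common cells, which forces $\alpha=\beta$, and $x$ matches this certificate. For the converse, a matched certificate never meets either condition for deletion.
\end{proof}

Thus, if both final sets are nonempty, they are the same singleton. We may therefore define
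\[
G(x)=\begin{cases}
\bot&\text{if }\A_n=\emptyset,\\
\top&\text{if }\A_n\ne\emptyset\text{ and }\B_n=\emptyset,\\
\widehat\sigma&\text{if }\A_n=\B_n=\{\alpha\}\text{ and $\alpha$ has label }\sigma.
\end{cases}
\]

\begin{lemma}\label{lem:gate}
The gate $G$ has the following properties.
\begin{enumerate}
\item $G(x)=\widehat\sigma$ if and only if $x$ matches a certificate with label $\sigma$.
\item $G$ is monotone.
\item For every $x\in L^n$, at most $2cw$ active cells hold improper values.
\end{enumerate}
\end{lemma}

\begin{proof}
The first property follows from Claim~\ref{cl:end}. For the second, let $x\le y$. The runs on $x$ and $y$ may have different active cells, but they remain comparable.

\begin{claim}\label{cl:couple}
For all $i$ we have $\A_i(x)\subseteq\A_i(y)$ and $\B_i(x)\supseteq\B_i(y)$.
\end{claim}

\begin{proof}
We use induction on $i$, the case $i=0$ being trivial.

Suppose that $\alpha\in\A_{i-1}(x)$ is deleted at step $i$ of the run on $y$. Then $i\in S_\alpha$ and $\alpha_i\not\le y_i$, and $i\in S_\beta$ for some $\beta\in\B_{i-1}(y)\subseteq\B_{i-1}(x)$. The pair $\alpha,\beta$ shows that $i$ is also active for $x$. Since $x_i\le y_i$, we have $\alpha_i\not\le x_i$. So the run on $x$ deletes $\alpha$ too, which proves the first inclusion.

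Suppose next that $\beta\in\B_{i-1}(y)$ is deleted at step $i$ of the run on $x$. Then $i\in S_\beta$ and $x_i\not\le\beta_i$, and $i\in S_\alpha$ for some $\alpha\in\A_{i-1}(x)\subseteq\A_{i-1}(y)$. So $i$ is also active for $y$, and $y_i\not\le\beta_i$. The run on $y$ deletes $\beta$ too, which proves the second inclusion.
\end{proof}

If $G(x)=\bot$, there is nothing to prove. If $G(x)=\top$, Claim~\ref{cl:couple} gives $\A_n(y)\ne\emptyset$ and $\B_n(y)=\emptyset$, so $G(y)=\top$. If $G(x)$ is proper, with $\A_n(x)=\{\alpha\}$, then $\alpha\in\A_n(y)$. In this case either $\B_n(y)=\emptyset$ and $G(y)=\top$, or $\A_n(y)=\B_n(y)=\{\alpha\}$ and $G(y)=G(x)$. Hence $G$ is monotone.

For the third property, call a cross \emph{open} after step $i$ if it is contained in the support of some member of $\A_i$. A cross that is not open never becomes open again. Suppose that $i$ is active and $x_i=\bot$. Supports are unions of crosses, so some cross containing $i$ is open before step $i$. This step deletes from $\A_{i-1}$ every certificate whose support contains $i$, so that cross is no longer open afterwards. Hence at most $cw$ active cells hold $\bot$. The same argument with $\B_i$ shows that at most $cw$ active cells hold $\top$.
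\end{proof}

\subsection{Hardness for the Tree of Gates}

Take a complete $n$-ary tree of height $h$. Every leaf holds two input bits, which we view as an element of $L$. The value of an internal node is $G$ applied to the values of its children. Let $f_{w,h}$ be the first coordinate of the value at the root.

\begin{theorem}\label{thm:lb}
The function $f_{w,h}$ is a total monotone Boolean function of $2n^h$ bits, and $D(f_{w,h})\ge(w^2/64)^h$.
\end{theorem}

\begin{proof}
It is monotone because $G$ is. Let $g_0$ be the identity on one bit, and let $g_h$ apply $g$ to $n$ disjoint copies of $g_{h-1}$. We regard $g_h$ as defined only if every copy of $g$ in it receives an input with a champion. Encode each bit $\sigma$ of such an input as $\widehat\sigma$. By Lemma~\ref{lem:gate}(1), the function $f_{w,h}$ then outputs the value of $g_h$. A query to the encoding can be answered with one query to the original input. So it suffices to show that $g_h$ is $q^h$-hard.

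We use the usual composition of adversaries \cite{Tal}. The function $g_0$ is $1$-hard. Suppose that $g_{h-1}$ is $d$-hard, and run its adversary separately in each of the $n$ copies. When copy $i$ receives its $d$-th query, ask the adversary of Lemma~\ref{lem:adv} for the value of cell $i$. Extend the previous $d-1$ answers in that copy to an input with this value, and answer the present and all later queries to the copy from that input.

After fewer than $qd$ queries, fewer than $q$ copies have been fixed in this way. Their values therefore extend to an input of $g$ with either output, and each remaining copy can still be given the value required of it. Hence $g_h$ is $qd$-hard.
\end{proof}

\section{Algorithms}\label{sec:UB}

We now prove the upper bounds. The \emph{coarse value} of a node is $\sigma$ if its value is $\widehat\sigma$, and is $*$ if its value is improper. By Lemma~\ref{lem:gate}(1), the coarse value of a node is determined by the coarse values of its children. This is the reason for the zero in our matrix.

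\subsection{A Fast Las Vegas Algorithm}

Figure~\ref{fig:alg} gives two recursive procedures. The first computes the coarse value of a node, and the second computes its value. We identify the children of a node with the cells, and every call uses fresh random bits.

\begin{figure}[ht]
\centering
\fbox{\parbox{0.93\textwidth}{
\textbf{Algorithm} $\Coarse(v)$
\begin{enumerate}
\item If $v$ is a leaf, read its two bits and return its coarse value.
\item Let $W$ be the set of all players. While $W\ne\emptyset$:
\begin{enumerate}
\item Choose $p\in W$ uniformly at random.
\item For each $i\in S_p$, call $\Coarse$ on child $i$. Let $z_i$ be the answer, with $*$ replaced by $0$.
\item If $p$ is the champion of $z$, return the label of $p$ if none of these answers was $*$, and return $*$ otherwise.
\item Replace $W$ by $\{a\in W: a\text{ beats }p\text{ in }z\}$.
\end{enumerate}
\item Return $*$.
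\end{enumerate}
\textbf{Algorithm} $\Exact(v)$
\begin{enumerate}
\item If $v$ is a leaf, read its two bits and return them.
\item Call $\Coarse$ on all $n$ children.
\item Run the elimination procedure. Whenever it reaches an active cell whose coarse value is $*$, call $\Exact$ on that child.
\item Return the resulting value of $G$.
\end{enumerate}}}
\caption{Zero-error evaluation of the tree of gates.}\label{fig:alg}
\end{figure}

\begin{theorem}\label{thm:ub}
$R_0(f_{w,h})\le w\,(2c^2w)^h$.
\end{theorem}

The proof rests on a pair of recurrences. Let $T_\co(h)$ and $T_\ex(h)$ be the largest expected numbers of bits read by $\Coarse$ and $\Exact$, respectively, at a node of height $h$. Both equal $2$ when $h=0$.

\begin{lemma}\label{lem:rec}
Both procedures always return the correct answer, and for $h\ge1$,
\begin{align*}
T_\co(h)&\le 2c^2w\cdot T_\co(h-1),\\
T_\ex(h)&\le cw^2\cdot T_\co(h-1)+2cw\cdot T_\ex(h-1).
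\end{align*}
\end{lemma}

\begin{proof}
Assume inductively that all recursive calls are correct. Let $x\in L^n$ list the values of the children, and let $z\in\{0,1\}^n$ list their coarse values with $*$ replaced by $0$. Both vectors are fixed by the input. Steps 2(c) and 2(d) of $\Coarse$ depend only on the entries of $z$ in $S_p$, so they can be carried out.

The vector $x$ matches a certificate of player $a$ exactly when $a$ is the champion of $z$ and $x$ is proper on $S_a$. Every round removes $p$ from $W$ or returns, while a champion of $z$ stays in $W$ until it is chosen. So the loop terminates and finds the champion if there is one. By Lemma~\ref{lem:gate}(1), the answer of $\Coarse$ is correct.

Let $W_j$ be the set $W$ after $j$ rounds, taken to be empty once the procedure has returned. At most $\binom{|W_j|}{2}$ ordered pairs $(a,p)$ of members of $W_j$ are such that $a$ beats $p$. Therefore $\mathbb E[\,|W_{j+1}|\mid W_j\,]\le|W_j|/2$, and $\Pr[W_j\ne\emptyset]\le s2^{-j}$. The expected number of rounds is at most
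\[
\sum_{j\ge0}\min\{1,s2^{-j}\}=\log s+2\le c .
\]
Each round makes at most $2cw$ calls. The answers to these calls do not depend on their internal randomness, so neither does the sequence of calls. Linearity of expectation now gives the first recurrence.

The procedure $\Exact$ knows $x_i$ at every active cell $i$, which is all that the elimination procedure needs. It is therefore correct. It makes $n=cw^2$ coarse calls and, by Lemma~\ref{lem:gate}(3), at most $2cw$ exact calls. The choice of these calls depends only on $x$. This gives the second recurrence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
Put $r=2c^2w$. Lemma~\ref{lem:rec} says that
\begin{equation}\label{eq:rec}
\begin{pmatrix}T_\co(h)\\T_\ex(h)\end{pmatrix}
\le
\begin{pmatrix}r&0\\cw^2&2cw\end{pmatrix}
\begin{pmatrix}T_\co(h-1)\\T_\ex(h-1)\end{pmatrix}.
\end{equation}
This nonnegative matrix maps the vector $(2,w)$ to $(2r,4cw^2)$, which is at most $r\cdot(2,w)$ in both coordinates because $c\ge2$. The initial vector $(2,2)$ is at most $(2,w)$. By induction, $T_\co(h)\le2r^h$ and $T_\ex(h)\le wr^h$. One exact call at the root evaluates $f_{w,h}$.
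\end{proof}

\subsection{A Polynomial of Low Degree}

The same recurrence bounds the degree.

\begin{theorem}\label{thm:ubdeg}
$\deg(f_{w,h})\le w\,(2c^2w)^h$.
\end{theorem}

\begin{proof}
For a node $v$, let $P^v_0$, $P^v_1$ and $P^v_*$ be the indicator functions of its three possible coarse values. Let $P^v_\top$ indicate that its value is $\top$. For $v$ of height $h$, let $\delta_\co(h)$ be the largest degree among the first three functions, and let $\delta_\ex(h)$ be the degree of the fourth. Both are at most $2$ when $h=0$.

Let $v$ be an internal node, and denote its children by $i\in[n]$. An input to $G$ matches at most one certificate. Writing $\alpha(i)$ for the bit that $\alpha$ assigns to cell $i$, we get, for $\sigma\in\{0,1\}$,
\[
P^v_\sigma=\sum_{\alpha\text{ with label }\sigma}\ \prod_{i\in S_\alpha}P^i_{\alpha(i)},
\qquad P^v_*=1-P^v_0-P^v_1 .
\]
Hence $\delta_\co(h)\le2cw\cdot\delta_\co(h-1)$.

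Next fix the coarse values $y\in\{0,1,*\}^n$ of the children. The elimination procedure then becomes a decision tree that asks, for cells with $y_i=*$, whether child $i$ has value $\top$. By Lemma~\ref{lem:gate}(3), this tree has depth at most $2cw$. So, given $y$, the indicator that $v$ has value $\top$ is a polynomial $Q_y$ of degree at most $2cw$ in $P^1_\top,\ldots,P^n_\top$. Consequently,
\[
P^v_\top=\sum_{y\in\{0,1,*\}^n}\Big(\prod_{i=1}^nP^i_{y_i}\Big)\,Q_y(P^1_\top,\ldots,P^n_\top),
\]
and $\delta_\ex(h)\le cw^2\cdot\delta_\co(h-1)+2cw\cdot\delta_\ex(h-1)$.

Thus the pair $(\delta_\co,\delta_\ex)$ satisfies \eqref{eq:rec}, and both degrees are at most $wr^h$. Finally, $f_{w,h}=P^v_1+P^v_\top$ for the root $v$.
\end{proof}

Taking $w$ to be a large constant already gives $R_0,\deg=O(D^{1/2+\varepsilon})$ for any fixed $\varepsilon>0$, from a single gate of constant size. For the main theorems we let $w$ grow.

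\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:deg}]
Put $\Lambda=\sqrt{\log N\log\log N}$ and $h=\lceil\sqrt{\log N/\log\log N}\,\rceil$. Let $w$ be the largest power of two with $2(cw^2)^h\le N$, where $c=4\log w+7$. For large $N$ we have $w\ge8$. Let $f$ be $f_{w,h}$, padded with dummy variables to $N$ bits.

Since $w^h\le\sqrt N$, we have $w=2^{O(\Lambda)}$. Since $c=O(\log N)$, we also have $c^h=2^{O(\Lambda)}$. Doubling $w$ multiplies $cw^2$ by at most $8$, so $N<2(8cw^2)^h$. Theorems~\ref{thm:lb}, \ref{thm:ub} and~\ref{thm:ubdeg} now give
\[
D(f)\ge\frac{N}{2(512c)^h}=N\cdot2^{-O(\Lambda)},
\qquad
\max\{R_0(f),\deg(f)\}\le w(2c^2)^h\sqrt N=\sqrt N\cdot2^{O(\Lambda)}.\qedhere
\]
\end{proof}

\subsection{Matrices of Low Rank}

We use the following simulation theorem of Chattopadhyay, Kouck\'y, Loff and Mukhopadhyay \cite{CKLM}. There is a constant $K$ such that, for every $f:\{0,1\}^N\to\{0,1\}$ and $k=\lceil K\log N\rceil$, computing $f(\langle x^1,y^1\rangle,\ldots,\langle x^N,y^N\rangle)$ takes $\Omega(k\,D(f))$ bits of deterministic communication. Here Alice holds $x^1,\ldots,x^N\in\{0,1\}^k$, Bob holds $y^1,\ldots,y^N\in\{0,1\}^k$, and the inner products are taken modulo $2$.

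\begin{proof}[Proof of Theorem~\ref{thm:cc}]
Define a monotone function $e$ of $k$ triples of bits $(t_j,u_j,v_j)$ by
\[
e=\bigvee_{J\subseteq[k],\ |J|\text{ odd}}\ \Big(\bigwedge_{j\in J}t_j\ \wedge\ \bigwedge_{j\notin J}(u_j\vee v_j)\Big).
\]
Let Alice encode a bit $x_j$ as $(x_j,1-x_j,1)$, and let Bob encode $y_j$ as $(y_j,1,1-y_j)$. In the bitwise AND of these triples, $t_j=x_jy_j$ and $u_j\vee v_j=1-x_jy_j$. So $e$ evaluates to $\langle x,y\rangle$.

Let $F$ apply the function $f$ of Theorem~\ref{thm:main} to $N$ disjoint copies of $e$. Then $F$ is monotone, and $M_F$ contains the communication problem of the simulation theorem as a submatrix. Its communication complexity is therefore at least $N^{1-o(1)}$. In particular, its rank is unbounded.

On the other hand, $F$ has $3kN$ variables and degree at most $3k\deg(f)$. Each monomial of $F$ contributes a matrix of rank one to $M_F$. By Theorem~\ref{thm:deg},
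\[
\log\operatorname{rank}M_F\le3k\deg(f)\cdot\log(3kN+1)\le N^{1/2+o(1)}.\qedhere
\]
\end{proof}

\appendix
\section{The Quadratic Upper Bounds for Monotone Functions}

The following classical fact \cite{Nisan,BdW} shows that the exponents in Theorems~\ref{thm:main} and~\ref{thm:deg} are optimal.

\begin{lemma}
Every monotone $f$ satisfies $D(f)\le R_0(f)^2$, $D(f)\le\deg(f)^2$ and $D(f)=O(R(f)^2)$.
\end{lemma}

\begin{proof}
Assume that $f$ is not constant. A \emph{minterm} is a minimal set of variables that forces $f=1$ when set to $1$. A \emph{maxterm} is a minimal set that forces $f=0$ when set to $0$. Let $C$ be the largest size of a minterm or maxterm.

Every minterm meets every maxterm. Query all variables of one minterm. Each minterm or maxterm of the resulting restriction is obtained from one of $f$ by removing the queried variables. So the largest maxterm size drops by at least one, and the largest minterm size does not grow. After at most $C$ such rounds the function is constant, and hence $D(f)\le C^2$.

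Setting all variables outside a minterm to $0$ leaves an AND function, and setting all variables outside a maxterm to $1$ leaves an OR function. Thus $f$ has an AND or an OR of $C$ variables as a restriction. It follows that $R_0(f)\ge C$, $\deg(f)\ge C$ and $R(f)=\Omega(C)$.
\end{proof}

\end{document}
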